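\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Non-uniqueness for a system of qDNLS]{Non-uniqueness below $L^2$
for quadratic derivative and cubic Schr\"odinger systems on the line}
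\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schr\"odinger equation; Ill-posedness; Non-uniqueness;
Four-wave interaction}

\begin{document}

\begin{abstract}
The non-resonant Colin--Colin system is globally well-posed in
$L^2(\R)$, and its flow map is not $C^3$ below $L^2(\R)$.
We prove that, apart from one ratio of the coefficients,
uniqueness itself fails in $H^s(\R)$ for every $s<0$.
A dense set of data admits a continuum of solutions, each of which is a
strong limit of Schwartz solutions.
The same holds for two cubic Schr\"odinger equations with dispersion
coefficients of different moduli and any nonzero coupling,
although the uncoupled equations are well-posed for $s>-\frac12$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the initial value problem for
\begin{equation}\label{CC}
\begin{cases}
(i\p_t+\alpha\p_x^2)u=-(\p_xw)v,\\
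(i\p_t+\beta\p_x^2)v=-(\p_x\overline w)u,\\
(i\p_t+\gamma\p_x^2)w=\p_x(u\overline v),
\end{cases}
\qquad t>0,\ x\in\R,
\end{equation}
with $\alpha,\beta,\gamma\in\R\setminus\{0\}$.
This is the one-dimensional case of the laser-plasma model of Colin and
Colin \cite{CC}. If $a=(u,v,w)$ is a solution, then so is
\begin{equation}\label{scal}
\lambda a(\lambda^2t,\lambda x),
\end{equation}
so that the critical Sobolev index is $-\frac12$.
Put $\mu=\alpha\beta\gamma(\frac1\alpha-\frac1\beta-\frac1\gamma)$.
The condition $\mu>0$ says that there is no three-wave resonance.

We begin with what is known about \eqref{CC}.
For $\mu>0$, Hirayama \cite{Hi} obtained global well-posedness in
$L^2(\R)$. Hirayama, Kinoshita, and Okamoto \cite{HKO}, building on
\cite{Hi,HK}, found in all dimensions the regularities at which the flow
map is smooth, up to critical endpoints. For \eqref{CC} with $\mu>0$ and
$s<0$ (the case (A1) in \cite{HKO}), they showed that it is not $C^3$,
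and noted that this falls short of ill-posedness.
The distinction matters for this system: when $\alpha=\gamma$ and
$\beta+\gamma\ne0$, the flow map is never $C^2$, and yet well-posedness
holds for regular data \cite{HKO22,Ak}.
For $\beta+\gamma=0$, Kondo and Okamoto \cite{KO} proved non-existence.
Both of these cases have $\mu<0$. The range of analytic well-posedness
for a quadratic system without derivatives is studied in \cite{CD}.

Next, we recall the cubic Schr\"odinger equation on $\R$, which has the
same scaling. It is well-posed in $L^2$ \cite{Ts}, and its flow map is not
uniformly continuous for $s<0$ \cite{KPV,CCT03}.
Nevertheless, a priori bounds hold for some $s<0$ \cite{CCT08,KT}, and
Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} used complete
integrability to prove well-posedness for all $s>-\frac12$.
It is therefore natural to ask whether \eqref{CC} has a continuous flow
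below $L^2$, and whether such a flow can be expected without
integrability. We answer both questions in the negative.

\begin{defn}
A function in $C([0,1];H^s)$ is a \emph{limit solution} if it is the
limit in $C([0,1];H^s)$ of a sequence of Schwartz solutions.
\end{defn}

This is the notion of solution provided by a continuous extension of the
flow map, as in \cite{HKV}. Our main result is the following.

\begin{thm}\label{main1}
Let $\mu>0$, $(\beta,\gamma)\ne(-\alpha,-\alpha)$, and $s<0$.
For every $f$ in a dense subset of $H^s(\R)^3$, the system \eqref{CC} has
a family $\{a_\zeta\}_{\zeta\in[0,1]}$ of limit solutions with
$a_\zeta(0)=f$, no two of which agree on an interval $[0,T]$, $T>0$.
\end{thm}

In particular, there are no ball of $H^s$ and no time interval on which
the flow map extends continuously. Together with \cite{Hi}, this shows
that for these coefficients \eqref{CC} is well-posed in $H^s(\R)$ if and
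only if $s\ge0$. The same proof applies to the cubic system
\begin{equation}\label{CN}
\begin{cases}
(i\p_t+\beta\p_x^2)v=(b_{22}|v|^2+b|w|^2)v,\\
(i\p_t+\gamma\p_x^2)w=(b|v|^2+b_{33}|w|^2)w.
\end{cases}
\end{equation}

\begin{thm}\label{main2}
Let $\beta,\gamma,b\in\R\setminus\{0\}$, $|\beta|\ne|\gamma|$,
$b_{22},b_{33}\in\R$, and $s<0$.
Then the conclusion of Theorem~\ref{main1} holds for \eqref{CN} in
$H^s(\R)^2$.
\end{thm}

For $b=0$, the system \eqref{CN} is well-posed for $s>-\frac12$ by
\cite{HKV}. Thus an arbitrarily weak coupling moves the threshold from
$-\frac12$ to $0$, even when all signs are defocusing.

\begin{rem}
We do not settle the case $\beta=\gamma=-\alpha$ of \eqref{CC}, nor the
case $|\beta|=|\gamma|$ of \eqref{CN}. The latter contains the
integrable coupled systems \cite{ZS}.
\end{rem}

Let us describe the construction. A packet of frequency $N$ and mass
$N^{\eps}$ is small in $H^s$, but its envelope can be close to an
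unstable plane wave. It then amplifies a perturbation by a large power of
$N$ in a short time. Two auxiliary waves convert the amplified
perturbation, by a four-wave resonance, into a prescribed perturbation of
a packet of much lower frequency. An infinite chain of such packets
carries a parameter $\zeta$ from infinite frequency to finite frequencies
in an arbitrarily short time.
The main difficulty is that we lose track of a packet after it has been
used, while the signal it has sent is smaller than $N^{-1}$.
Proposition~\ref{dec} shows that its subsequent effect on lower
frequencies is $O(N^{-1-\vartheta})$, whatever its dynamics may be.

Non-uniqueness through a cascade from infinite frequency is due to
Palasek \cite{Pa} for a dyadic model, and to Coiculescu and Palasek
\cite{CP} for the Navier--Stokes equations. The idea of assembling a
solution from amplifiers and gates goes back to Tao \cite{Ta}.
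We also use the counterflow instability known in physics \cite{ITT},
approximate solutions of high order as in Grenier \cite{Gr}, multiphase
geometric optics as in \cite{CDS}, and the argument for polynomial growth
of Sobolev norms from \cite{Bo96,St}.
A different kind of non-uniqueness, for singular weak solutions on the
circle, is obtained by convex integration in \cite{Pe}.

\medskip
\noindent{\bf Notation.}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product
of $L^2(\R)$, $D=-i\p_x$, and
\[
\|f\|_m=\|\LR x^mf\|+\|\LR D^mf\|,\qquad m_0=40.
\]
We use freely that
$\|x^j\p_x^kf\|\lesssim\|f\|_{j+k}$ and
$\|f\|_k\lesssim\|f\|^{1-k/m}\|f\|_m^{k/m}$.
The Fourier transforms in $x$ and in $(t,x)$ are $\widehat f$ and
$\widetilde f$. The differential of a map over $\R$ is denoted by $d$,
and $\e_j$ is the $j$-th coordinate vector.
We fix an even $\chi\in C_0^\infty((-2,2))$ with $0\le\chi\le1$ and
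$\chi=1$ on $[-1,1]$.
A constant $C$ in an exponent depends only on the coefficients of the
system. Multiplicative constants may also depend on the other parameters
that are fixed before $N$.

In Section 2, we reduce the theorems to one inductive step and collect
properties of the flow. Section 3 treats the interaction of wave packets,
and Section 4 constructs the amplifier. The inductive step is proved in
Section 5.

\section{Preliminary}
\subsection{Reformulation and the key proposition}
Both systems have the form
\[
\cL a=F(a),\qquad (\cL a)_j=(i\p_t+\sigma_j\p_x^2)a_j.
\]
We write $S(t)$ for the free evolution, and call $\cL U-F(U)$ the
\emph{residual} of a function $U$.
For \eqref{CC}, put $a=(-i\overline u,v,w)$ and
$(\sigma_1,\sigma_2,\sigma_3)=(-\alpha,\beta,\gamma)$. Then
\begin{equation}\tag{Q}
F(a)=\big(-\overline{a_2Da_3},\ \overline{a_1Da_3},\
D(\overline{a_1a_2})\big).
\end{equation}
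Thus, for $\{p,q,l\}=\{1,2,3\}$, $F_l$ is the bilinear operator in
$\overline{a_p},\overline{a_q}$ with symbol $\iota_l\xi_3$ on the plane
$\xi_1+\xi_2+\xi_3=0$, where $\iota=(-1,1,1)$.
Since $\mu=\sigma_1\sigma_2+\sigma_2\sigma_3+\sigma_3\sigma_1>0$, we have
\begin{equation}\label{Om}
|\Omega(\xi)|\sim|\xi|^2,\qquad
\Omega(\xi):=\sigma_1\xi_1^2+\sigma_2\xi_2^2+\sigma_3\xi_3^2,
\end{equation}
on this plane. In particular, $\sigma_p+\sigma_q\ne0$ for all $p,q$.
We also consider the systems
\begin{equation}\tag{C}
F_p(a)=\sum_qb_{pq}|a_q|^2a_p,\qquad
b_{pq}\in\R,\quad \sigma_p+\sigma_q\ne0,
\end{equation}
with two or three components. The system \eqref{CN} is the case
$(a_2,a_3)=(v,w)$, $b_{23}=b_{32}=b$.
Let $\varrho=2|a_1|^2+|a_2|^2+|a_3|^2$ for (Q), and let $\varrho$ be any
$|a_p|^2$ for (C). Then
\begin{equation}\label{mass}
\p_t\varrho=\p_x\mathfrak j,\qquad
|\mathfrak j|\lesssim|a||\p_xa|+|a|^3.
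\end{equation}
We denote the global flow on $L^2$ by $\Phi_t$; see Lemma~\ref{loc}.

\begin{defn}
A \emph{pseudo-orbit from $f$} is a right-continuous $L^2$-valued
function $a(t)$ which follows the flow except for finitely many jumps.
The difference $a(0)-f$ counts as a jump.
Its \emph{defect} is the sum of the $L^2$ norms of the jumps.
\end{defn}

Given $\eps>0$, an integer $m_*\ge m_0$, and $R\gg1$, we set
\begin{equation}\label{par}
N=R^{1/\eps^4},\qquad \eta(R)=N^{-1-2\eps^2},\qquad R'=N^3.
\end{equation}
A pair $(f,\varphi)$ is \emph{$R$-admissible} if $f$ is a Schwartz datum,
$\varphi\in C_0^\infty([-R,R])$, and
\[
\|f\|\le R,\qquad\|\varphi\|=1,\qquad
\|f\|_{m_*},\ \|\varphi\|_{m_*}\le R^{m_*}.
\]
Let $\cO_\zeta(f,\varphi,R)$ be the set of pseudo-orbits on $[0,1]$ from
$f+\zeta\eta(R)\varphi\e_2$ with defect at most $\eta(R)/R$.

\begin{prop}\label{key}
Assume the hypotheses of Theorem~\ref{main1} or \ref{main2}, with
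$-1\le s<0$. There are $\eps$ and $m_*$ such that the following holds for
all large $R$. For each $R$-admissible $(f,\varphi)$, there exist an
$R'$-admissible $(f',\varphi')$, $t'\in(0,R^{-1})$, $\psi\in H^1$, and
$\mathfrak p\in\C$ with
\[
\|f'-f\|_{H^s}\le R^{-1},\qquad\|\psi\|_{H^1}\le N^2,
\]
such that, for all $\zeta\in[0,1]$ and $a'\in\cO_\zeta(f',\varphi',R')$,
\begin{enumerate}
\item[\rm(a)] $|(a_2'(t'),\psi)-\mathfrak p-\zeta|\le R^{-1}$;
\item[\rm(b)] there is $a\in\cO_\zeta(f,\varphi,R)$ with
$\|a'(t)-a(t)\|_{H^s}\le R^{-1}$ and $\|a(t)\|_{m_0}\le N$ on $[0,1]$.
\end{enumerate}
\end{prop}

We first deduce the theorems from this proposition.

\begin{proof}[Proof of Theorems~\ref{main1} and \ref{main2}]
It is enough to treat $s\ge-1$. Take any Schwartz $f_0$ and any
$\varphi_0\in C_0^\infty$ of norm one. They form an $R_0$-admissible pair
for all large $R_0$. Iterating Proposition~\ref{key}, we obtain
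$R_{k+1}=N_k^3$, pairs $(f_k,\varphi_k)$, and
$t_k,\psi_k,\mathfrak p_k$. The sequence $f_k$ converges in $H^s$ to some
$f$ with $\|f-f_0\|_{H^s}\le2/R_0$. Such limits are dense.

Fix $\zeta$, and let $a^{K}$ be the Schwartz solution with datum
$f_K+\zeta\eta(R_K)\varphi_K\e_2$. These data tend to $f$.
Repeated use of (b) gives $a^{K,k}\in\cO_\zeta(f_k,\varphi_k,R_k)$ for
$k<K$, with
\[
\|a^K(t)-a^{K,k}(t)\|_{H^s}\le2/R_k,\qquad
\|a^{K,k}(t)\|_{m_0}\le N_k.
\]
For fixed $k$, the functions $a^{K,k}$ take values in a compact subset of
$L^2$, and by the equation
$\|a^{K,k}(t)-a^{K,k}(\tau)\|\le C_k|t-\tau|+1/R_k$.
As $k$ is arbitrary, the Arzel\`a--Ascoli theorem gives a subsequence of
$a^K$ which converges in $C([0,1];H^s)$. Its limit $a_\zeta$ has datum
$f$. By (a),
\[
|(a_{\zeta,2}(t_k),\psi_k)-\mathfrak p_k-\zeta|
\le R_k^{-1}+2N_k^2R_{k+1}^{-1}\to0.
\]
Since $t_k\to0$, the restriction of $a_\zeta$ to any $[0,T]$ determines
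$\zeta$.
\end{proof}

\subsection{Multilinear estimates and the flow}
Let $\lambda=\tau+\sigma_j\xi^2$ on the $j$-th component.
Following \cite{Bo93,GTV}, we put
$\|a\|_{X^b}=\|\LR\lambda^b\widetilde a\|_{L^2}$ and
\[
\|a\|_Y=\|a\|_{X^{1/2}}+\|\widetilde a\|_{L^2_\xi L^1_\tau},\qquad
\|G\|_{\cN}=\|G\|_{X^{-1/2}}
+\|\LR\lambda^{-1}\widetilde G\|_{L^2_\xi L^1_\tau}.
\]
On a bounded interval $I\ni t_0$, the restriction norms satisfy the
standard linear estimate
$\|a\|_{Y(I)}\lesssim\|a(t_0)\|+\|\cL a\|_{\cN(I)}$ (see
\cite[Section 2]{GTV}). The Cauchy--Schwarz inequality gives
$X^{-2/5}\subset\cN$ and
\begin{equation}\label{int}
\|a\|_Y^2\lesssim\|a\|_{X^0}\|a\|_{X^1},\qquad
\|G\|_{\cN}^2\lesssim\|G\|_{X^0}\|G\|_{X^{-1}}.
\end{equation}
The $L^6$ Strichartz estimate and interpolation give
$X^{2/5}\subset L^4_{tx}$. We also have
\begin{equation}\label{bil}
\Big\|\int_*\LR{\sigma_p\xi_p-\sigma_q\xi_q}^{\frac14}
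|\widetilde a_p(\tau_p,\xi_p)||\widetilde g_q(\tau_q,\xi_q)|\Big\|_{L^2}
\lesssim\|a\|_{X^{19/40}}\|g\|_{X^{19/40}},
\end{equation}
where $\int_*$ is the convolution integral. Indeed, for free waves the
estimate holds with the weight $|\sigma_p\xi_p-\sigma_q\xi_q|^{1/2}$ by a
change of variables. One transfers it to $X^{11/20}$ and interpolates
with the $L^4$ estimate.

\begin{lemm}\label{mult}
The multilinear map associated with $F$ is bounded from $Y\times Y$ to
$\cN$ for {\rm(Q)}, and from $Y\times Y\times Y$ to $\cN$ for {\rm(C)}.
For {\rm(Q)}, the symmetric bilinear map also satisfies
\begin{equation}\label{Xm1}
\|F(a,g)\|_{X^{-1}}\lesssim\|\LR D^{-1}a\|_{X^1}\|g\|_{X^1}.
\end{equation}
\end{lemm}

\begin{proof}
For (C), use $L^{4/3}\subset X^{-2/5}$. For (Q), we may assume that the
Fourier transforms are nonnegative. Let $K=\max\LR{\xi_j}$. By
\eqref{Om}, the largest of the three modulations $\LR\lambda$ is
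$\gtrsim K^2$. If it belongs to an input, we put that input in $X^{1/2}$,
the other in $L^4$, and the output in $L^{4/3}$.
If it belongs to the output, the $X^{-1/2}$ norm is bounded by
$\|a\|_{L^4}\|g\|_{L^4}$. So is the $L^2_\xi L^1_\tau$ part when the
output frequency is $\sim K$, because
$\|K\LR\lambda^{-1}\one_{\LR\lambda\gtrsim K^2}\|_{L^2_\tau}\lesssim1$.
Otherwise both inputs have frequency $\sim K$, and we sum the same bound
over dyadic $K$ by the Cauchy--Schwarz inequality.
The estimate \eqref{Xm1} follows in the same way from
$|\xi_3|\lesssim K^{-1}\max\LR\lambda$.
\end{proof}

\begin{lemm}\label{loc}
There is $r_0>0$ such that, for $|t|\le2$, the map $\Phi_t$ is smooth on
$\{\|f\|\le r_0\}$, with bounded first and second differentials.
For each integer $m\ge0$,
\begin{equation}\label{tame}
\|\Phi_tf\|_m\lesssim_m\|f\|_m,\qquad
\|d\Phi_t(f)h\|_m\lesssim_m\|h\|_m+\|f\|_m\|h\|.
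\end{equation}
The same estimates hold in $H^m$, and
$\|\LR D^m\Phi_tf\|_{Y([-2,2])}\lesssim_m\|f\|_{H^m}$.
If $U\in C^1_tL^2\cap C_tH^2$ stays in this ball and has residual $G$,
then
\begin{equation}\label{stab}
\|U(t)-\Phi_tU(0)\|\lesssim\|G\|_{L^1([0,t];L^2)}.
\end{equation}
If $G$ is small in $L^2_{tx}$, then also
$\|U-\Phi_tU(0)\|_{Y([0,1])}\lesssim\|G\|_{L^2_{tx}}$.
\end{lemm}

\begin{proof}
The contraction argument in $Y$ gives the first assertion, and a
continuity argument gives the last one.
For \eqref{tame}, we estimate $x^j\p_x^ka$ in $Y$ by induction on $j+k$
and then on $j$. The commutators with $x^j$ contain fewer powers of $x$
and are estimated in $L^2_{tx}\subset\cN$. In the nonlinearity, we put
$x^j$ on one factor. The terms in which one factor carries the whole
order are absorbed by smallness, and the others are bounded by
interpolation. The linearized equation is treated in the same way.
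Finally, \eqref{stab} follows from
$\p_\tau\big(\Phi_{t-\tau}U(\tau)\big)=-i\,d\Phi_{t-\tau}(U(\tau))G(\tau)$,
where $-i$ is understood to act on $G$.
\end{proof}

By \eqref{scal}, data with $\|f\|\le B$, $B\ge2$, can be made small at the
cost of powers of $B$ in all norms and in the length of the time
interval. In particular, Lemma~\ref{loc} applies to them for
$|t|\le cB^{-4}$, with a loss $B^{C(m+1)}$ in \eqref{tame} and no loss in
the $L^2$ Lipschitz constant. The flow is global by \eqref{mass}.

\begin{lemm}\label{grow}
Let $B\ge2$, and let $a$ be a pseudo-orbit from $f$ on an interval of
length at most $B$. If $\|f\|_{m_0}\le B$ and the jumps have total size
at most $B$ in $\|\cdot\|_{m_0}$, then $\|a(t)\|_{m_0}\le B^C$.
\end{lemm}

\begin{proof}
Write $m=m_0$. After scaling, the $L^2$ norm is small. We claim that
\begin{equation}\label{incr}
\|\Phi_1f\|_{H^m}^2\le\|f\|_{H^m}^2+C\|f\|_{H^m}^{2-1/(4m)}.
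\end{equation}
For (Q), the time derivative of $\|a\|_{H^m}^2$ is a constant multiple of
\[
\im\int_{\xi_1+\xi_2+\xi_3=0}\xi_3\sum_j\iota_j\LR{\xi_j}^{2m}\,
\widehat a_1(\xi_1)\widehat a_2(\xi_2)\widehat a_3(\xi_3).
\]
The region $|\xi|\le2$ is harmless. Set
$g(\xi)=(1-\chi(|\xi|))\Omega(\xi)^{-1}\sum_j\iota_j\LR{\xi_j}^{2m}$,
a real symbol of order $2m-2$, and integrate by parts in time.
The boundary terms have symbol $\xi_3g$ and are
$O(\|a\|_{H^{m-1/8}}^2\|a\|)$. The remaining terms are time integrals of
\[
\im\int g(\xi)\xi_3\xi_3'\,\widehat a_p(\xi_p)\widehat a_q(\xi_q)
\overline{\widehat a_p(\xi_p')\widehat a_q(\xi_q')},
\]
where $\xi,\xi'$ lie in the plane and $\xi_l=\xi_l'$.
Exchanging $\xi$ and $\xi'$, we may replace $g(\xi)$ by
$\frac12(g(\xi)-g(\xi'))$. Let $k=\sigma_p\xi_p-\sigma_q\xi_q$, define
$k'$ likewise, and let $K=1+|\xi|+|\xi'|$. Since $\sigma_p+\sigma_q\ne0$,
we have $|\xi-\xi'|\sim|k-k'|$. Hence the symbol is
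\[
O\big(K^{2m-\frac14}\LR k^{\frac14}\LR{k'}^{\frac14}\big).
\]
For (C), the time derivative is already a sum of such quartic terms, with
symbols $b_{pq}(\LR{\xi_p}^{2m}-\LR{\xi_p'}^{2m})$ obeying the same bound.
Two of the four frequencies have size $\sim K$. We apply \eqref{bil}
twice, noting that sharp time cutoffs are bounded on $X^{19/40}$. This
gives the bound $\|\LR D^{m-1/8}a\|_Y^2\|a\|_Y^2$, and \eqref{incr}
follows by interpolation.

By \eqref{tame}, a jump $h$ within a unit interval changes the value at
its end by $O(\|h\|_{H^m}+\|h\|\|a\|_{H^m})$ in $H^m$. Iterating
\eqref{incr}, we obtain $\|a(t)\|_{H^m}\le B^C$.
Finally, let $X^2=\int\LR x^{2m}\varrho\,dx$, summed over $p$ for (C).
Between jumps, \eqref{mass} and
$\|\LR x^{m-1}\p_xa\|\lesssim X^{1-1/m}\|a\|_{H^m}^{1/m}$ give
$X'\le B^CX^{1-1/m}$. Therefore $X\le B^C$.
\end{proof}

\section{Interaction of wave packets}
Fix a finite set $\cC\subset\R$ of velocities. For $c\in\R$, set
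\[
k_j^c=\frac c{2\sigma_j},\qquad
\theta_j^c=k_j^cNx-\sigma_j(k_j^cN)^2t,\qquad
(M_t^cz)_j(x)=e^{i\theta_j^c(t,x)}z_j(x-cNt).
\]
Then $\cL M_t^c=M_t^c\cL$. For a family of envelopes
$Z=(Z^c)_{c\in\cC}$, we write $M_tZ=\sum_cM_t^cZ^c$.
These packets meet at $t=0$.

The effective cubic terms in the $p$-th equation will be
\begin{equation}\label{cub}
\mathsf b\,(M_t^cZ^c)_p(M_t^{c'}Z^{c'})_q
\overline{(M_t^{c''}Z^{c''})_q}.
\end{equation}
Here $\mathsf b=b_{pq}$ for (C). For (Q), only $q\ne p$ occurs, and
\begin{equation}\label{coef}
\mathsf b=-\iota_p\iota_l\frac{k_3k_3'}{\Omega(k)},\qquad
k_p=k_p^c,\quad k_q=k_q^{c'},\quad k_q'=k_q^{c''},\quad k_l'=k_l,
\end{equation}
where $\sum k_j=\sum k_j'=0$, and $\mathsf b=0$ if $k=0$.
For $c=c'=c''\ne0$, the coefficient does not depend on $c$. We denote it
by $b_{pq}$. These coefficients define a system of type (C), the
\emph{envelope system}, whose flow we denote by $\Psi_t$.
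For (C), $\Psi=\Phi$. For (Q), we have $b_{pp}=0$ and
$b_{23}=b_{32}\ne0$.
The \emph{uncoupled flow} evolves $Z^0$ by $\Phi$ and the other $Z^c$ by
$\Psi$. We also define
\begin{equation}\label{J}
J_p(Z)(x)=-\frac iN\sum\mathsf b\int_\R Z_p^c(x-c\tau)Z_q^{c'}(x-c'\tau)
\overline{Z_q^{c''}(x-c''\tau)}\,d\tau,
\end{equation}
where the sum is over $q$ and $(c,c',c'')\ne(0,0,0)$ with
$\theta_p^c+\theta_q^{c'}=\theta_q^{c''}$. In each term the velocities
are not all equal, so $\|J(Z)\|_1\lesssim N^{-1}\|Z\|_{10}^3$.

\begin{prop}\label{dec}
Let $0\in\cC$. There is $\vartheta>0$ with the following property.
Let $2\le B\le N^\vartheta$, $\|Z\|_{m_0}\le B$,
$t_*\in[B^{-1},\frac12]$, and $N\|e\|+N^2\|e\|_{H^{-1}}\le B$.
Let $a$ be a pseudo-orbit on $[0,1]$ from $M_{-t_*}Z+e$ with defect at
most $N^{-2}$. Then the uncoupled flow has a pseudo-orbit $Z(t)$ from $Z$
such that
\begin{enumerate}
\item[\rm(i)] $\|Z(t)\|_{m_0}\le B^C$ and
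$\|a(t)-M_{t-t_*}Z(t)\|\le B^CN^{-1}$ on $[0,1]$;
\item[\rm(ii)] the jumps have total size at most $N^{-1/2}$ in
$\|\cdot\|_{m_0}$;
\item[\rm(iii)] if $J(Z(t_*-))$ is subtracted from the jump of $Z^0$ at
$t_*$, then the jumps of $Z^0$ have total size at most $N^{-1-\vartheta}$
in $L^2$.
\end{enumerate}
\end{prop}

The proof rests on two lemmas about one unit of time.
Let $P_0=\one_{|D|\le N^{1/2}}$, $W=N^{1/(8m_0)}$, and
\[
\Pi=\chi(D/W)\one_{|x|\le W^2}\chi(D/W),\qquad
\Pi_t^\perp=1-\sum_{c\in\cC}M_t^c\Pi(M_t^c)^{-1}.
\]
The summands have disjoint frequency supports and $0\le\Pi\le1$. Hence
$\Pi_t^\perp$ is a contraction, and it commutes with $P_0$. Moreover,
\begin{equation}\label{Pi}
\Pi P_0=\Pi,\qquad\|\Pi h\|_{m_0}\lesssim N^{1/4}\|h\|,\qquad
\|(1-\Pi)h\|\lesssim W^{-1}\|h\|_1.
\end{equation}
In both lemmas, $Z$ is sufficiently small in $L^2$, $\|Z\|_{m_0}\le B$,
and $N$ exceeds a large power of $B\ge2$. We put $I=[t_0,t_0+1]$ and let
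$Z(t)$ be the uncoupled evolution with $Z(t_0)=Z$.

\begin{lemm}\label{step}
The function $r(t)=\Phi_{t-t_0}M_{t_0}Z-M_tZ(t)$ satisfies
$\|r(t)\|\le B^CN^{-1}$ on $I$. If $0\in\cC$ and $t_0\in\Z+\frac12$, then
\[
\|P_0(r(t_0+1)-r_*)\|\le B^CN^{-3/2},
\]
where $r_*=d\Phi_{1/2}(Z^0(0))J(Z(0))$ if $t_0=-\frac12$, and $r_*=0$
otherwise.
\end{lemm}

\begin{lemm}\label{trans}
In the operator norm on $L^2$,
\begin{equation}\label{tr1}
\|(d\Phi_1(M_{t_0}Z)-S(1))\Pi_{t_0}^\perp\|\le B^CW^{-1/5}.
\end{equation}
If $\cC=\{1\}$, then also
\begin{equation}\label{tr2}
\|d\Phi_1(M_{t_0}^1Z)-M^1_{t_0+1}d\Psi_1(Z)(M^1_{t_0})^{-1}\|
\le B^CW^{-1/5}.
\end{equation}
\end{lemm}

These lemmas are proved in the next subsection.

\begin{proof}[Proof of Proposition~\ref{dec}]
We translate $t_*$ to $0$ and rescale by a factor at most $B^C$, so that
the $L^2$ norms are small and the initial time lies in $\Z+\frac12$.
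We keep the same letters for the rescaled objects. There are at most
$B^C$ unit intervals $[t_n,t_{n+1}]$ to consider.

Given $Z(t_n-)$, let $e_n=a(t_n)-M_{t_n}Z(t_n-)$. We transfer to the
envelopes the part of $e_n$ which lies near the packets in phase space:
\[
Z^c(t_n)=Z^c(t_n-)+\Pi(M^c_{t_n})^{-1}e_n.
\]
Then $a(t_n)=M_{t_n}Z(t_n)+\Pi_{t_n}^\perp e_n$. We follow the uncoupled
flow up to $t_{n+1}$, except that $Z^0$ receives the additional jump
$\Pi J(Z(0-))$ at $t=0$.

As long as the jumps have total size at most one in $\|\cdot\|_{m_0}$,
Lemma~\ref{grow} gives $\|Z(t)\|_{m_0}\le B^C$. Taylor's formula,
Lemmas~\ref{step} and \ref{trans}, and \eqref{Pi} then yield
\[
e_{n+1}=S(1)\Pi_{t_n}^\perp e_n+r_n
+O\big(B^CW^{-1/5}\|e_n\|+\|e_n\|^2+B^CN^{-2}\big),
\]
where $\|r_n\|\le B^CN^{-1}$ and $\|P_0r_n\|\le B^CN^{-1}W^{-1}$.
The initial error satisfies the same two bounds as $r_n$.
The operator $S(1)\Pi_{t_n}^\perp$ is a contraction commuting with $P_0$.
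For small $\vartheta$, we therefore obtain successively
\[
\|e_n\|\le B^CN^{-1},\qquad\|P_0e_n\|\le B^CN^{-1}W^{-1/5}.
\]
By \eqref{Pi}, the jumps have total size at most $B^CN^{-3/4}$ in
$\|\cdot\|_{m_0}$. This closes the induction and proves (ii).
At intermediate times, (i) follows from Lemma~\ref{step}.
Finally, (iii) follows from $\|\Pi e_n\|\le\|P_0e_n\|$ and
$\|(1-\Pi)J\|\le B^CN^{-1}W^{-1}$.
\end{proof}

\subsection{Proof of key lemmas}

\begin{proof}[Proof of Lemma~\ref{step}]
\underline{Step 1: Expansion.}
We work with finite sums of terms $z(t,x)e^{i(kNx-\omega N^2t)}\e_j$,
where $k$ and $\omega$ are independent of $N$. Such a term is
\emph{characteristic} if $\omega=\sigma_jk^2$, that is, if its phase is
some $\theta_j^c$. Let $\pi$ retain the characteristic terms. We have
$\cL=N^2\cL_2+N\cL_1+\cL_0$, where these operators act on the amplitude
$z$ by
\[
\cL_2=\omega-\sigma_jk^2,\qquad
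\cL_1=i(N^{-1}\p_t+2\sigma_jk\p_x),\qquad\cL_0=\sigma_j\p_x^2.
\]
Likewise $F=NF^{(1)}+F^{(0)}$, where in $F^{(1)}$ the derivative falls on
the phase. For (C), $F^{(1)}=0$. If $U$ is characteristic, then
$\pi F^{(1)}(U)=0$ by \eqref{Om}, and we can define
\[
\cK(U)=\cL_2^{-1}F^{(1)}(U),\qquad
Q(U)=\pi\big(F^{(0)}(U)+dF^{(1)}(U)\cK(U)\big).
\]
The symbol of $\cK_l$ is $-\iota_lk_3/\Omega(k)$. Hence $Q$ consists of
the characteristic terms among \eqref{cub} and, for (Q), of $F$ applied
to the packet of velocity zero. Write $Q=Q_s+Q_\times$, where $Q_s$
contains the monomials whose factors all have the same velocity.
Then $U_0=M_tZ(t)$ solves $\cL U_0=Q_s(U_0)$.

For a characteristic $V$ to be chosen, put
$U=\sum_{i=0}^3N^{-i}U_i$, where
\begin{align*}
U_1&=\cK(U_0)+V,\\
U_2&=\cL_2^{-1}(1-\pi)
\big(F^{(0)}(U_0)+dF^{(1)}(U_0)U_1-\cL_1\cK(U_0)\big),\\
U_3&=\cL_2^{-1}(1-\pi)\big(\mathcal R-\cL_1U_2-\cL_0\cK(U_0)\big),\\
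\mathcal R&=dF^{(0)}(U_0)U_1+F^{(1)}(U_1)+dF^{(1)}(U_0)U_2.
\end{align*}
We have $\pi\mathcal R=dQ(U_0)V+H$, where $H$ depends only on $U_0$.
Every term of $H$ contains a factor of nonzero velocity, because
$F^{(1)}$ vanishes on zero phases. Up to terms with a factor $N^{-2}$,
the residual of $U$ is
$-Q_\times(U_0)+N^{-1}(\cL V-dQ(U_0)V-H)$. We therefore solve
\begin{equation}\label{V}
\cL V=dQ_s(U_0)V+NQ_\times(U_0)+H,\qquad V(t_0)=-\cK(U_0)(t_0).
\end{equation}
In the initial condition, each term is assigned the characteristic phase
with the same $k$. The equation \eqref{V} splits by velocity into
linearized uncoupled equations for $c\in\cC$ and free equations for
finitely many $c\notin\cC$.

\underline{Step 2: Estimates.}
Call a product of amplitudes of $U_0$, or of their derivatives,
\emph{mixed} if two factors have different velocities. Because of the
weights, a mixed product is $O(B^C\LR{Nt}^{-4})$ in $H^{30}$. In
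particular, the amplitudes of $NQ_\times(U_0)$ are $O(B^C)$ in
$L^1_tH^{30}$. By \eqref{tame}, those of $V$ are $O(B^C)$ in $H^{30}$ for
$|t-t_0|\le2$. By the equations, each application of $N^{-1}\p_t$ to an
amplitude costs at most two derivatives. Thus the terms omitted above are
$O(B^CN^{-2})$ in $L^2$.

The only other term in the residual is $-N^{-1}dQ_\times(U_0)V$.
Each of its monomials has two factors $z(t,x-cNt)$ and $z'(t,x-c'Nt)$
with $c\ne c'$. The envelopes $z,z'$ are $O(B^C)$ in $L^2_xL^\infty_t$,
since their time derivatives are $O(B^C)$ in $L^1_tL^2_x$. A change of
variables shows that the product of the two factors is $O(B^CN^{-1/2})$
in $L^2_{tx}$. Hence the residual is $O(B^CN^{-3/2})$ in $L^2_{tx}$.
Since $U(t_0)=M_{t_0}Z+O(B^CN^{-2})$, Lemma~\ref{loc} gives
\begin{equation}\label{rr}
r=N^{-1}(\cK(U_0)+V)+O(B^CN^{-3/2})\quad\text{in }L^\infty(I;L^2).
\end{equation}
This proves the first assertion. Using \eqref{int} for $V$, $U_2$, and
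$U_3$, we also obtain
\begin{equation}\label{rY}
\|r-N^{-1}\cK(U_0)\|_{Y(I)}\le B^CN^{-1/2}.
\end{equation}

\underline{Step 3: Low frequencies.}
On a term with $k\ne0$, the operator $P_0$ gains $N^{-1}$. The terms of
$\cK(U_0)$ with $k=0$ are mixed, because $\sigma_p+\sigma_q\ne0$. They
are thus $O(B^CN^{-4})$ at both ends of $I$. It remains to compute the
zero phase part of $V$, which solves the equation linearized at $Z^0$.

The mixed terms of $H$ contribute $O(B^CN^{-1})$. Its other terms have
the form $g(t,x-cNt)$, with $c\ne0$ and
$|\p_x^kg|\le B^C\LR x^{-2}$ for $k\le2$. The function
$G=\int_{t_0}^tg(\tau,x-cN\tau)\,d\tau$ and its first two $x$-derivatives
are $O(B^CN^{-1})$ in $L^\infty$ and $O(B^C)$ in $L^1$. Hence
$\|G\|_{H^2}\le B^CN^{-1/2}$. Subtracting $-iG$ from the solution, we see
that such a term contributes $O(B^CN^{-1/2})$.

Finally, $NQ_\times(U_0)$ is negligible unless $0\in I$. If $0\in I$, we
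freeze the envelopes and the linearized propagator at $t=0$ in Duhamel's
formula. The error is at most
$B^C\int N|t|\LR{Nt}^{-4}dt\le B^CN^{-1}$, and the result is $Nr_*$ by
\eqref{J}. The second assertion follows from \eqref{rr}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{trans}]
Let $\|h\|=1$ and $g=\chi(t-t_0)S(t-t_0)\Pi_{t_0}^\perp h$. We claim that
\begin{equation}\label{ls}
\|\LR{x-cNt}^{-1}g\|_{L^2_{tx}}\lesssim W^{-1/2},\qquad c\in\cC.
\end{equation}
Indeed, $(M^c_{t_0})^{-1}\Pi_{t_0}^\perp h=h_1+\chi(D/W)(xh_2)$, where
$\widehat h_1$ is supported in $|\xi|\ge W$, $\|h_1\|\lesssim1$, and
$\|h_2\|\le W^{-2}$. For $h_1$, use the local smoothing estimate
$\|S(t)h_1\|_{L^\infty_xL^2_t}\lesssim\||D|^{-1/2}h_1\|$. For $h_2$, note
that the commutator of $x$ with $S(t)\chi(D/W)$ has norm $O(W)$.

Let $g_K$, $K\ge1$, be the Littlewood--Paley pieces of $g$. By \eqref{ls}
for $K\lesssim N$, and by local smoothing for $K\gg N$, the weighted norms
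in \eqref{ls} of $g_K$ and $K^{-1}\p_xg_K$ are $O(\nu_K)$, where
$\nu_K=W^{-1/2}$ and $\nu_K=K^{-1/2}$, respectively.

Consider (Q), and cut off all functions in time by $\chi(t-t_0)$.
For $y=M_t^cZ^c(t)$, we have $\|y\|_{X^1}\le B^C$, and
$\|\LR D^{-1}y\|_{X^1}\le B^CN^{-1}$ if $c\ne0$. The decay of $Z^c$ and
\eqref{Xm1} give
\[
\|F(y,g_K)\|_{X^0}\le B^C(K+|c|N)\nu_K,\qquad
\|F(y,g_K)\|_{X^{-1}}\le B^C(K+|c|N)^{-1}.
\]
For $y=N^{-1}\cK(U_0)$, we have $\|y\|_{X^1}\le B^CN$, and similarly
\[
\|F(y,g_K)\|_{X^0}\le B^C(1+K/N)\nu_K,\qquad
\|F(y,g_K)\|_{X^{-1}}\le B^CN/K.
\]
In both cases, \eqref{int} and $X^0\subset\cN$ yield
$\|F(y,g_K)\|_{\cN}\le B^C\nu_K^{1/2}$. Summing in $K$ and using
\eqref{rY} with Lemma~\ref{mult}, we obtain
\[
\|dF(\Phi_{t-t_0}M_{t_0}Z)g\|_{\cN(I)}\le B^CW^{-1/5}.
\]
For (C), this follows directly from \eqref{ls} and \eqref{rY}.
Hence $g$ solves the linearized equation up to this error, which proves
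\eqref{tr1}.

To prove \eqref{tr2}, decompose $h=\Pi_{t_0}^\perp h+M^1_{t_0}h_3$, with
$\|h_3\|_{m_0}\lesssim N^{1/4}$. For the first part, apply \eqref{tr1}
both to $\Phi$ and to the Galilean invariant flow $\Psi$. For the second,
apply Lemma~\ref{step} to $Z$ and to $Z+N^{-1/2}h_3$, and subtract.
As the second differentials are bounded, the error is $O(B^CN^{-1/2})$.
\end{proof}

\section{Amplification by an unstable packet}
From now on, we assume the hypotheses of Proposition~\ref{key}. Thus
$\sigma_2=\beta$, $\sigma_3=\gamma$, and $b:=b_{23}=b_{32}\ne0$ in the
envelope system. In addition to \eqref{par}, we set
\[
A=N^\eps,\qquad E=N^{\eps^2},\qquad L=N^{\eps^3},\qquad
n=N/A,\qquad\delta=A^{-1/2}\eta(R').
\]
We take $\eps$ so small that each of
$R,L,E,A,N^{\min(\vartheta,|s|)}$ dominates all the powers of the
preceding one that occur below. In this section, we use the variables
rescaled by the factor $A$ in \eqref{scal}. Accordingly, $n$ replaces $N$
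in $M_t^c$, $\theta_j^c$, and $P_0$.

\subsection{Plane waves}
Let $\kappa_2=-(\beta+\gamma)/(2\beta)$, $\kappa_3=0$, and
$\nu_p=b_{p2}+b_{p3}$. For $\rho\in[0,1]$, the envelope system has the
solution
\begin{equation}\label{pw}
Z_p=\rho\,e^{i(\kappa_px-\sigma_p\kappa_p^2t-\nu_p\rho^2t)},
\qquad p=2,3,
\end{equation}
with $Z_1=0$ for (Q). After these phases are factored out, the linearized
equations are
\begin{equation}\label{lin}
i(\p_t+2\sigma_p\kappa_p\p_x)g_p+\sigma_p\p_x^2g_p
=2\rho^2\sum_{q=2,3}b_{pq}\re g_q.
\end{equation}
The real parts $r_p=\re g_p$ satisfy
\[
(\p_t+2\sigma_p\kappa_p\p_x)^2r_p+\sigma_p^2\p_x^4r_p
=2\sigma_p\rho^2\sum_qb_{pq}\p_x^2r_q.
\]
The dispersion relation for $e^{i(kx-\omega t)}$ is therefore
\begin{equation}\label{disp}
\begin{gathered}
\mathcal P_2\mathcal P_3=4\beta\gamma b^2\rho^4k^4,\\
\mathcal P_p=(\omega-2\sigma_p\kappa_pk)^2-\sigma_p^2k^4
-2\sigma_pb_{pp}\rho^2k^2.
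\end{gathered}
\end{equation}
Let $\Lambda$ be the supremum of $\im\omega$ over its roots, for
$\rho\in[0,1]$ and $k\in\R$.

\begin{lemm}\label{plane}
We have $0<\Lambda<\infty$, and the $L^2$ propagator of \eqref{lin} has
norm $\lesssim(1+t)^3e^{\Lambda t}$, uniformly in $\rho$.
Suppose that $(\rho_0,k_0,\omega_0)$ satisfies \eqref{disp} and
$\lambda:=\im\omega_0>0$. Then the solution $G$ of \eqref{lin} with
$\rho=\rho_0$ and $G(0)=i\cos(k_0x)\e_2$ has
$G_2=G_+(t)e^{ik_0x}+G_-(t)e^{-ik_0x}$, where
\[
\max_{[T_0,T_0+1]}(|G_+|+|G_-|)\gtrsim e^{\lambda T_0}
\quad\text{for all large }T_0.
\]
\end{lemm}

\begin{proof}
The symbol of \eqref{lin}, acting on $(g,\overline g)$, is a $4\times4$
matrix which is skew-Hermitian up to a uniformly bounded matrix. Hence
$\Lambda<\infty$, and the off-diagonal part of its Schur form is
uniformly bounded. This gives the upper bound.

For $\rho=0$, the roots $2\beta\kappa_2k+\beta k^2$ of $\mathcal P_2$ and
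$-\gamma k^2$ of $\mathcal P_3$ differ by $(\beta+\gamma)(k^2-k)$. They
cross transversally at $k=1$. For small $\rho$, the two polynomials thus
have a common simple root $\omega_*$ for some $k=1+o(1)$. Near this root,
$\mathcal P_2\mathcal P_3=-4\beta\gamma(\omega-\omega_*)^2(1+o(1))$.
By Rouch\'e's theorem, \eqref{disp} has roots
$\omega_*\pm ib\rho^2(1+o(1))$. Hence $\Lambda>0$.

For the last assertion, note that $\rho_0k_0\ne0$, $r(0)=0$, and
$\p_tr(0)=\beta k_0^2\cos(k_0x)\e_2$. The Laplace transform of the
$e^{ik_0x}$ coefficient of $r_2$ is a nonzero multiple of
$\mathcal P_3/(\mathcal P_2\mathcal P_3-4\beta\gamma b^2\rho_0^4k_0^4)$.
It has a pole at $\omega_0$, since $\mathcal P_3\ne0$ there by
\eqref{disp}. Thus this coefficient is an exponential polynomial in which
$e^{-i\omega_0t}$ occurs. The lower bound follows from the equivalence of
norms on the finite-dimensional span of its translates.
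\end{proof}

Let $\varsigma=\eps^7\Lambda/160$, and fix $(\rho_0,k_0,\omega_0)$ with
$\lambda\ge\Lambda-\varsigma$. By Lemma~\ref{plane}, we can choose $T$
and a sign such that
\begin{equation}\label{T}
\delta e^{\lambda T}\sim E^{-1},\qquad|G_\pm(T)|\gtrsim e^{\lambda T}.
\end{equation}
Then $T\le10\eps^{-4}\Lambda^{-1}\log N$, so that
$e^{2\varsigma T}\le L^{1/8}$. We put $T_*=T+n^{-1/2}$.

\subsection{Localized packets}
Let $\rho(y)=\rho_0\chi(y)$.

\begin{lemm}\label{base}
There are smooth functions $Z^b$ and
$\mathcal U=M^1_{t-T_*}Z^b+e^b$ on $[0,T]$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $Z^b$ has only the components
$Z_p^b=e^{i(\kappa_px-\sigma_p\kappa_p^2t)}z_p(t,x/L)$, $p=2,3$. The
functions $z_p$ are supported in $|y|\le2$, and for each fixed $k$,
\[
z_p=\rho(y)e^{-i\nu_p\rho(y)^2t}+O(L^{-1+o(1)})\quad\text{in }C^k_{ty}.
\]
\item[\rm(ii)] For {\rm(C)}, $e^b=0$. For {\rm(Q)},
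$e^b=n^{-1}z_1(t,y)e^{-i(\Theta_2+\Theta_3)}\e_1$, where
$y=(x-n(t-T_*))/L$ and $\Theta_p$ is the linear phase for which
$\mathcal U_p=z_p(t,y)e^{i\Theta_p}$. The function $z_1$ is supported in
$|y|\le2$ and is $O(N^{o(1)})$ in $C^k_{ty}$.
\item[\rm(iii)] In $L^2$, the residual of $\mathcal U$ is at most
$N^{-3}\delta$, and the residual of $Z^b$ in the envelope system is at
most $L/n$.
\end{enumerate}
\end{lemm}

\begin{proof}
Insert this form of $\mathcal U$ into (Q). With $k_p=k_p^1$ for $p=2,3$,
$k_1=-k_2-k_3$, and $\{p,q\}=\{2,3\}$, we obtain
\begin{align*}
\Omega(k)z_1&=k_3\overline{z_2z_3}+n^{-1}(\cdots),\\
(i\p_t+2i\sigma_p\kappa_pL^{-1}\p_y+\sigma_pL^{-2}\p_y^2)z_p
&=k_3\overline{z_1z_q}+n^{-1}(\cdots).
\end{align*}
The omitted terms are differential polynomials in $z,\overline z$ with
coefficients polynomial in $L^{-1},n^{-1}$, and they respect the phase
symmetries of (Q). For $n^{-1}=0$, these equations reduce to the envelope
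system. For (C), we have the envelope system from the start.

We solve the equations by formal power series in $L^{-1}$ and $n^{-1}$,
in the form $z_p=e^{-i\nu_p\rho^2t}(\rho+\cdots)$. The coefficients of
$z_1$ are determined algebraically. Each new coefficient $g_p$ in $z_p$
has to satisfy
\[
i\p_tg_p=2\rho^2\sum_qb_{pq}\re g_q+(\text{known terms}),\qquad g_p(0)=0.
\]
One integration in $t$ gives $\re g$, and a second one gives $\im g$.
By induction, all coefficients are polynomials in $t$ whose coefficients
are smooth and supported in $|y|\le2$. Since $T=O(\log N)$, and $\delta$
and $L$ are fixed powers of $N$, truncation at a sufficiently high fixed
order proves the lemma.
\end{proof}

Let $\cT(t,\tau)$ be the propagator of the envelope system linearized at
$Z^b$. With the sign in \eqref{T}, define
\[
\varphi_*=ic_L\chi(2x/L)\cos(k_0x)e^{i\kappa_2x},\qquad
\psi_*=L^{-1/2}\chi(2x/L)e^{i(\kappa_2\pm k_0)x},
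\]
where $c_L\sim L^{-1/2}$ is such that $\|\varphi_*\|=1$. Put
$h_*=\delta\,\cT(T,0)(\varphi_*\e_2)$.

\begin{lemm}\label{prop}
For $0\le\tau\le t\le T$, we have
$\|\cT(t,\tau)\|\le L^{1/4}e^{\lambda(t-\tau)}$. Moreover,
$|(h_{*,2},\psi_*)|\gtrsim E^{-1}$.
\end{lemm}

\begin{proof}
The first component, if present, decouples and has constant norm. After
removing the phases $\kappa_px-\sigma_p\kappa_p^2t$, the other two solve
\[
i(\p_t+2\sigma_p\kappa_p\p_x)h_p+\sigma_p\p_x^2h_p
=(\mathcal Hh+\mathcal S\overline h)_p,
\]
where $\mathcal H$ is Hermitian because $b_{23}=b_{32}$. The matrices
$\mathcal H,\mathcal S$ and their derivatives are bounded, and their
$x$-derivatives are $O(L^{-1+o(1)})$.

Consider a time interval of fixed length $\tau_0$, with $\|h\|=1$
initially. Split $h=h'+h''$, where $h'=\chi(D/L^{1/4})h$. Both parts solve
the equation up to $o(1)$ in $L^2$. We localize $h'$ by a partition of
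unity $\sum\chi_i^2=1$ at scale $L^{1/2}$. Each $\chi_ih'$ solves the
equation linearized at a plane wave \eqref{pw}, with errors whose
$\ell^2_iL^2$ norm is $O(L^{-1/4})$. By Lemma~\ref{plane},
$\|h'\|\le C(1+\tau_0)^3e^{\Lambda\tau_0}+o(1)$. For $h''$, we have
\begin{align*}
\frac d{dt}\|h''\|^2
&=-2\im\sum_{p,q}\int\overline{\mathcal S_{pq}}h_p''h_q''\,dx+o(1),\\
\frac d{dt}\int\overline{\mathcal S_{pq}}h_p''\,\p_x^{-2}h_q''\,dx
&=i(\sigma_p+\sigma_q)\int\overline{\mathcal S_{pq}}h_p''h_q''\,dx+o(1).
\end{align*}
Hence $\|h''\|\le1+o(1)$. Choosing $\tau_0$ large and iterating, we get
$\|\cT(t,\tau)\|\lesssim e^{(\Lambda+\varsigma)(t-\tau)}$. This implies
the first assertion.

On $|x|\le L$, the function $Z^b$ differs from \eqref{pw} with
$\rho=\rho_0$ by $O(L^{-1+o(1)})$. Thus $c_L\chi(2x/L)G(t,x)$, multiplied
by the phases in \eqref{pw}, solves the linearized equation with error
$O(L^{-1+o(1)}e^{\Lambda t})$. At time $T$, it differs from $h_*/\delta$
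by at most $L^{-1/2}e^{\lambda T}$. The second assertion follows from
\eqref{T}.
\end{proof}

\begin{prop}\label{amp}
Suppose that $\mathcal W=\mathcal U+\mathcal E$ is smooth, has residual
at most $N^{-2}\delta$ in $L^2$, and satisfies
$\|\mathcal E(t)\|\le A^{-1/4}$ on $[0,T]$. Let $\zeta\in[0,1]$, and let
$a$ be a pseudo-orbit from
$\mathcal W(0)+\zeta\delta M^1_{-T_*}(\varphi_*\e_2)$ with defect at most
$\delta/N$. Then
\[
\|a(T)-\mathcal W(T)-\zeta M^1_{T-T_*}h_*\|\le L^CE^{-2}.
\]
\end{prop}

\begin{proof}
The $L^2$ norms of $a$ and $\mathcal W$ are $O(L^{1/2})$. Divide $[0,T]$
into at most $L^3$ intervals $[t_i,t_{i+1}]$ of length $\Delta\sim L^{-2}$,
on each of which Lemmas~\ref{loc} and \ref{trans} apply after scaling,
with $B=L^C$. Let
$h_i=(M^1_{t_i-T_*})^{-1}(a(t_i)-\mathcal W(t_i))$.

Up to an error $L^CA^{-1/4}$ in operator norm, we can replace
$d\Phi_\Delta(\mathcal W(t_i))$ by
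$d\Phi_\Delta(M^1_{t_i-T_*}Z^b(t_i))$, and then, by \eqref{tr2}, by the
conjugate of $d\Psi_\Delta(Z^b(t_i))$. The latter differential is
$\cT(t_{i+1},t_i)+O(L^C/n)$. To see this, differentiate
$d\Psi_{t_{i+1}-t}(Z^b(t))\cT(t,t_i)$ in $t$ and use
Lemma~\ref{base}(iii). Therefore, by \eqref{stab},
\[
h_{i+1}=\cT(t_{i+1},t_i)h_i
+O\big(L^C(A^{-1/4}+\|h_i\|)\|h_i\|+\epsilon_i\big),\qquad
\sum_i\epsilon_i\lesssim\delta/N.
\]
Assume that $\|h_i\|\le2L^{1/4}\delta e^{\lambda t_i}$ for $i<k$. This
bound is at most $L/E$ by \eqref{T}. The discrete Duhamel formula and
Lemma~\ref{prop} give
\[
\|h_k-\zeta\delta\,\cT(t_k,0)(\varphi_*\e_2)\|
\le L^CE^{-1}\delta e^{\lambda t_k}.
\]
This closes the induction, and the case $t_k=T$ is the assertion.
\end{proof}

\section{Proof of Proposition~\ref{key}}
We return to the original variables, and call the variables of Section 4
\emph{scaled}. Put $\eta=\eta(R)=N^{-1}E^{-2}$, $t'=T/A^2$, and
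$t_*=T_*/A^2$. Note that $A^{-2}\le t_*\le LA^{-2}$, so Lemma~\ref{loc}
applies on $[-t_*,t_*]$ to data of norm at most $R^C$.

By the hypotheses, there is a component $j$ with $\sigma_j\ne\sigma_2$.
This is the only place where we use that
$(\beta,\gamma)\ne(-\alpha,-\alpha)$ for \eqref{CC}, or that
$\beta\ne\gamma$ for \eqref{CN}. We set
\[
c_\pm=\frac12\Big(1\pm\frac{\sigma_j}{\sigma_2}\Big),\qquad
\cC=\{0,1,c_-,c_+\}.
\]
These four velocities are distinct, since $\sigma_j\ne0,\pm\sigma_2$.

\begin{lemm}\label{Jform}
Suppose that $Z^1$ has only the components $2$ and $3$, and that
$Z^{c_\pm}=z_\pm\e_j$. Then
\begin{align*}
J(Z)={}&-i\sum_p\phi_pZ_p^0\e_p\\
&-\frac{i\mathsf b_*}N\e_2\int Z_2^1(y)z_-(c_+x+c_-y)
\overline{z_+(c_-x+c_+y)}\,dy,
\end{align*}
where $\mathsf b_*\ne0$ is a constant and $N\phi_p$ is a fixed linear
combination of the masses $\|Z_q^c\|^2$, $c\ne0$.
\end{lemm}

\begin{proof}
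The condition $\theta_p^c+\theta_q^{c'}=\theta_q^{c''}$ means that either
$c=0$ and $c'=c''$, or
\[
c\ne0,\qquad c'=\frac c2\Big(1-\frac{\sigma_q}{\sigma_p}\Big),\qquad
c''=\frac c2\Big(1+\frac{\sigma_q}{\sigma_p}\Big).
\]
The first case, and the second with $q=p$, give the terms with $\phi_p$.
Let $c\ne0$ and $q\ne p$. For (Q), the coefficient \eqref{coef} vanishes
if $p=3$, since then $k_3'=0$.

If $\sigma_q=\sigma_p$, which can happen only for (Q), then $c'=0$ and
$c''=c$. Both components must be present at velocity $c$, so the only
remaining case is $(p,q)=(2,3)$. There $k_3=0$, and the coefficient
vanishes again.

If $\sigma_q\ne\sigma_p$, then $c'$ and $c''$ are distinct and nonzero.
This forces $q=j$, and hence $c=1$, $p=2$, and $(c',c'')=(c_-,c_+)$.
For (C), the coefficient is $b$. For (Q), we have
$k_3k_3'=k_3^{c_-}k_3^{c_+}\ne0$ if $j=3$, and
$k_3=k_3'=-k_1^{c_+}\ne0$ if $j=1$. The substitution $y=x-\tau$ in
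\eqref{J} gives the stated formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
\underline{Step 1: The new data.}
In the scaled variables, let $g_0=Z_2^b(T)$ and $g_1=P_0h_{*,2}$.
By Lemma~\ref{prop}, $\|g_1\|\lesssim L^{1/4}E^{-1}$ and
$|(g_1,\psi_*)|\gtrsim E^{-1}$. The function $\psi_*$ is supported in
$|y|\le L$, we have $\|\widehat\psi_*\|_{L^1}\lesssim L^{-1/2}$, and the
$L^2$ norm of $\widehat\psi_*$ on $|\xi|>L$ is $O(L^{-1})$.
By Plancherel's theorem, there is $|\xi_0|\le L$ for which the numbers
\[
\ell_k=\int_{|y|\le E^{1/4}}g_k(y)e^{-i\xi_0y}\,dy,\qquad k=0,1,
\]
satisfy $|\ell_1|\ge E^{-1}$. Also $|\ell_0|\lesssim L$.
With $\kappa=A\xi_0/(c_+-c_-)$, define the auxiliary waves
\[
z_-(x)=\frac{i}{\mathsf b_*\ell_1E^2}\,
\varphi\Big(\frac x{c_+}\Big)e^{ic_-\kappa x},\qquad
z_+(x)=\chi\Big(\frac x{c_-R}\Big)e^{ic_+\kappa x}.
\]
We take the initial envelopes
\[
Z^1=AZ^b(0,A\,\cdot),\qquad Z^{c_\pm}=\Psi_{-t_*}(z_\pm\e_j).
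\]
Their masses determine numbers $\phi_p$ as in Lemma~\ref{Jform}, with
$|\phi_p|\lesssim AL/N$. To cancel in advance the part of $J$ which does
not depend on $\zeta$, we set
\[
J_0=-i\sum_p\phi_pf_p\e_p+\frac{\ell_0}{\ell_1}\eta\varphi\e_2,\qquad
Z^0=f-J_0.
\]
Finally, let $e=Ae^b(0,A\,\cdot)$ and
\[
f'=M_{-t_*}Z+e,\qquad
\varphi'\e_2=M^1_{-t_*}\big(A^{1/2}\varphi_*(A\,\cdot)\e_2\big).
\]
For $m\le m_*$, admissibility and \eqref{tame} give
\begin{equation}\label{size}
\|J_0\|_m\lesssim\frac{AL}NR^{m+1},\qquad
\|Z\|_m\lesssim A^{C(m+1)},\qquad
\|Z^0\|_{m_0}+\|Z^{c_\pm}\|\le R^C.
\end{equation}
The packets are centered at positions and frequencies $O(N)$. Hence
$(f',\varphi')$ is $R'$-admissible. For $c\ne0$, we have
\begin{equation}\label{Hs}
\|M_t^cz\|_{H^s}\lesssim N^s\|z\|_{H^1}.
\end{equation}
Since $k_2^1+k_3^1\ne0$, we also have
$N\|e\|+N^2\|e\|_{H^{-1}}\le A^C$. It follows that
$\|f'-f\|_{H^s}\le A^CN^s\le R^{-1}$.

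\medskip
\underline{Step 2: Amplification.}
Let $a'\in\cO_\zeta(f',\varphi',R')$. Let $\mathcal E$ be the function
\[
\Phi_tZ^0+\sum_\pm M^{c_\pm}_{t-t_*}\Psi_tZ^{c_\pm}
\]
written in the scaled variables. Then $\|\mathcal E\|\le R^CA^{-1/2}$.
Each summand is an exact solution, because $Z^{c_\pm}$ has only one
component. Thus the residual of $\mathcal W=\mathcal U+\mathcal E$
consists of that of $\mathcal U$ and of products of different packets.
On $[0,T]$, the centers of the packets are at mutual distance
$\gtrsim n^{1/2}$. By \eqref{tame} and \eqref{size}, these products are
\[
O\big(N^CA^{Cm_*}n^{-(m_*-2)/2}\big)
\]
in $L^2$. As $C$ is independent of $\eps$ and $m_*$, we can now fix $m_*$
so that this is at most $N^{-3}\delta$. Proposition~\ref{amp} therefore
applies to $a'$.

Pair its conclusion with $M^1_{T-T_*}(\psi_*\e_2)$, and divide by
$(h_{*,2},\psi_*)$. This proves (a), with error $L^C/E$ and with
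$\mathfrak p$ determined by $\mathcal W(T)$. In the original variables,
the resulting test function satisfies
$\|\psi\|_{H^1}\lesssim NEA^{-1/2}\le N^2$.

\medskip
\underline{Step 3: The amplified envelope.}
The function $a'$ is a pseudo-orbit from $f'$ with defect at most
$2\eta(R')\le N^{-2}$. Let $Z(t)$ be given by Proposition~\ref{dec} with
$B=A^C$, and put $z(y)=A^{-1}Z_2^1(t_*-,y/A)$.

Propositions~\ref{dec}(i) and \ref{amp} give two descriptions of
$a'(t')$. In the scaled variables, apply $P_0(M^1_{T-T_*})^{-1}$ to both.
The other packets contribute $O(A^CN^{-1})$. Removing $P_0$ from $Z^1$
and $g_0$, and passing from $T$ to $T_*$, cost $O(A^CN^{-1/2})$. Hence
\[
\|z-g_0-\zeta g_1\|\le L^CE^{-2}.
\]
In the scaled variables, the initial value of $Z^1$ has norm
$\|Z^b(0)\|_{m_0}\le L^C$, its jumps have total size at most one, and
$T_*\le L$. Lemma~\ref{grow} gives $\|z\|_{m_0}\le L^C$. In particular,
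$\int_{|y|>E^{1/4}}|z|\,dy\le E^{-2}$. Consequently,
\begin{equation}\label{read}
\int z(y)e^{-i\xi_0y}\,dy=\ell_0+\zeta\ell_1+O(E^{-7/4}).
\end{equation}

\medskip
\underline{Step 4: Conversion to low frequency.}
By Proposition~\ref{dec}(ii) and Lemma~\ref{loc},
$Z^{c_\pm}(t_*-)=z_\pm\e_j+O(N^{-1/2})$ in $L^2$. The flow $\Psi$
conserves the mass of each component. Thus the masses of the envelopes
with $c\ne0$ differ from their initial values by $O(A^CN^{-1/2})$, and
$\|Z_1^1(t_*-)\|\le N^{-1/2}$ for (Q). By interpolation with
Proposition~\ref{dec}(i), we may apply Lemma~\ref{Jform} to $Z(t_*-)$,
with the $\phi_p$ of Step 1, at the cost of an error $O(A^CN^{-5/4})$.

We have $\|Z^0(t_*-)-f\|\le L^CA^{-2}$. The first term in
Lemma~\ref{Jform} is therefore
$-i\sum_p\phi_pf_p\e_p+O(L^C/(AN))$. By the choice of $z_\pm$ and
$c_++c_-=1$, the second term is
\[
\frac\eta{\ell_1}\e_2\int z(y)e^{-i\xi_0y}
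\varphi\Big(x+\frac{c_-y}{c_+A}\Big)
\chi\Big(\frac xR+\frac{c_+y}{c_-RA}\Big)dy.
\]
Replacing the last two factors by $\varphi(x)\chi(x/R)=\varphi(x)$ costs
$O(\eta EL^C/A)$ in $L^2$. With \eqref{read} and $|\ell_1|\ge E^{-1}$, we
obtain
\begin{equation}\label{Jfin}
J(Z(t_*-))=J_0+\zeta\eta\varphi\e_2+O(\eta E^{-1/2}).
\end{equation}

For $\|g\|_{H^2}\le1$, the function $\Phi_tf+g$ has residual
$O(R^C\|g\|_{H^2})$ on $[0,t_*]$. By \eqref{stab},
\[
\Phi_{t_*}(f+g)=\Phi_{t_*}f+g+O(t_*R^C\|g\|_{H^2}).
\]
For $g=-J_0$ and $g=\zeta\eta\varphi\e_2$, the error is $O(L^C/(AN))$ by
\eqref{size}. Proposition~\ref{dec}(iii) and \eqref{Jfin} now give
\begin{align*}
Z^0(t_*)&=\Phi_{t_*}(f-J_0)+J(Z(t_*-))+O(N^{-1-\vartheta})\\
&=\Phi_{t_*}(f+\zeta\eta\varphi\e_2)+O(\eta E^{-1/2}).
\end{align*}
Define $a(t)=\Phi_t(f+\zeta\eta\varphi\e_2)$ for $t<t_*$, and
$a(t)=Z^0(t)$ for $t\ge t_*$. Its defect is
$O(\eta E^{-1/2}+N^{-1-\vartheta})\le\eta/R$, so that
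$a\in\cO_\zeta(f,\varphi,R)$. Moreover, $\|a(t)\|_{m_0}\le A^C$ and
$\|a(t)-Z^0(t)\|\le A^C/N$ on $[0,1]$.
By Proposition~\ref{dec}(i) and \eqref{Hs},
\[
\|a'(t)-a(t)\|_{H^s}\le A^CN^s\le R^{-1}.
\]
This proves (b), and the proof of Proposition~\ref{key} is complete.
\end{proof}

\end{document}
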